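# The Wright graph of the Cremona group is relatively hyperbolic and has asymptotic dimension eight

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $k$ be an algebraically closed field. The (modified) *Wright graph* $\Gamma$ has vertex set $\mathrm{Bir}(\mathbb P^2)/\mathrm{PGL}_3(k)$, and two vertices are adjacent if they differ by a Jonquières map. It is quasi-isometric to the 1-skeleton of Wright's complex [W, L2].

Lonjou's *quasi-adjacency graph* $\Delta$ has additional edges, given by the maps with at most nine base points in almost general position: no four on a line, no seven on a conic, and no two proximate to a third.

**Previous results.** Lonjou [L2] proved that $\Gamma$ contains a quasi-isometrically embedded $\mathbb Z^2$, so is not hyperbolic. She also proved that $\Delta$ is hyperbolic and unbounded.

Blanc and Furter [BF] gave an algorithm for distances in $\Gamma$. They studied the *dynamical length* $\mathfrak d(f)$, which is the stable translation length of $f$ on $\Gamma$. They proved that it is positive for Halphen twists, for regularisable loxodromic maps, and for some other loxodromic maps.

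I know of no earlier upper bound for the dimension of quasi-flats in $\Gamma$, or for the asymptotic dimension of either graph.

**New results.** Let $S$ be a smooth projective surface with a birational map to $\mathbb P^2$, such that $K_S^2=0$ and $-K_S$ is nef. Each birational morphism $S\to\mathbb P^2$ defines a vertex of $\Gamma$. Let $P_S$ be the subgraph spanned by these vertices.

We define relative hyperbolicity as in [GM]. To each $P_S$ attach the graph with vertex set $P_S\times\mathbb N$, identifying $P_S\times\{0\}$ with $P_S$. Its edges join $(x,j)$ to $(x,j+1)$, and join $(x,j)$ to $(y,j)$ when $d_{P_S}(x,y)\le 2^j$. Then $\Gamma$ is *hyperbolic relative to the $P_S$* if the resulting graph $\Gamma^{\rm cusp}$ is hyperbolic.

**Theorem A.**

1. The $P_S$ are isometrically embedded in $\Gamma$, and they embed quasi-isometrically in $\mathbb R^8$ with uniform constants. Some of them are quasi-isometric to $\mathbb R^8$.
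2. $\Gamma$ is hyperbolic relative to the $P_S$.
3. For $r\ge2$, every quasi-isometric embedding $\mathbb R^r\to\Gamma$ has image in a bounded neighbourhood of a unique $P_S$. Such an embedding exists if and only if $r\le8$.

**Theorem B.** $\operatorname{asdim}\Gamma=\operatorname{asdim}\Delta=8$. In particular, $\Delta$ is not a quasi-tree.

**Corollary C.** There is an absolute constant $\varepsilon_0>0$ with the following properties. If the dynamical degree $\lambda(f)$ exceeds $1$, then $f$ has stable translation length at least $\varepsilon_0$ on $\Delta$. Otherwise $f$ has bounded orbits on $\Delta$. Moreover, $\mathfrak d(f)\ge\varepsilon_0$ for all loxodromic maps and all Halphen twists, and $\mathfrak d(f)=0$ for all other maps.

Theorem A strengthens both of Lonjou's theorems. It locates all the failure of hyperbolicity of $\Gamma$ in the $P_S$, and $\Delta$ is quasi-isometric to $\Gamma$ with the $P_S$ coned off (Lemma 5). The eight-dimensional flats themselves are implicit in the Halphen construction of [L2].

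**Tools.** We use the infinite Weyl group of [BC, BF] and a version of Lonjou's Voronoi tessellation [L1]. We quote three results.

- **(BF)** [BF, Theorem 1 and the lemma preceding it.] The Jonquières length of a map depends only on its homaloidal type. There is a shortest factorisation whose first factor has its base points among those of the map.
- **(KR)** [KR, Proposition 2.6.] In a hyperbolic graph, make each member of a uniformly quasiconvex family into a clique. The new graph is hyperbolic, and old geodesics are uniformly Hausdorff close in it to new ones.
- **(BD)** [BD, Theorem 1.] Let $h$ be a Lipschitz function on a geodesic space. Suppose that for each $r$, the preimages of intervals of length $r$ have $\operatorname{asdim}\le n$ uniformly. Then the space has $\operatorname{asdim}\le n+1$.

Throughout, $K$ denotes an absolute constant that may change from line to line, and $K(\cdot)$ depends only on its arguments.

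## 2. The Weyl group and two auxiliary graphs

### Hyperbolic space

We use finitely supported real Picard–Manin classes $c=d\ell-\sum m_pe_p$, where $p$ runs over the proper and infinitely near points of $\mathbb P^2$. We have $c^2=d^2-\sum m_p^2$, and we put $\omega(c)=3d-\sum m_p$.

Call $z$ *positive* if $z^2\ge0$ and $z\cdot\ell>0$. Let $\mathbb H$ be the set of positive classes of square $1$, with the metric $\cosh\rho(c,c')=c\cdot c'$. Every finite subset of $\mathbb H$ lies in a finite-dimensional real hyperbolic subspace. The vertex set of $\Gamma$ is identified with $V=\mathrm{Bir}(\mathbb P^2)\ell\subset\mathbb H$.

For $c\in\mathbb H$ and positive $z,z'$, the Cauchy–Schwarz inequality in $c^\perp$ gives
$$z\cdot z'\le 2(c\cdot z)(c\cdot z').\tag{1}$$

Let $s$ be positive and isotropic. Then $\log(c\cdot s)$ is a Busemann function, and $\{c:c\cdot s\le M\}$ is a convex horoball. In the upper half-space model with $s$ at infinity, $c$ has height $u_c=1/(c\cdot s)$. The horizontal Euclidean distance $\delta_s$, defined on positive classes not proportional to $s$, satisfies
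$$\delta_s(z,z')^2=-\Big(\frac z{z\cdot s}-\frac{z'}{z'\cdot s}\Big)^2\le\frac{2\,z\cdot z'}{(z\cdot s)(z'\cdot s)}.\tag{2}$$
For $p\in[a,b]$ we have the usual formulas
$$\cosh\rho(a,b)=\frac{\delta_s(a,b)^2+u_a^2+u_b^2}{2u_au_b},\qquad u_p^2\le\delta_s(a,p)\,\delta_s(p,b)+\max(u_a,u_b)^2.\tag{3}$$

### The Weyl group

Following Harbourne [H], take a cuspidal curve of arithmetic genus one. Its Picard group is $\mathbb Z\oplus(k,+)$. Choose $t_0,t_1,\ldots\in k$ linearly independent over the prime field. Embed the curve in $\mathbb P^2$ by the class $(3,t_0)$, and for $i\ge1$ let $q_i$ be the smooth point of class $(1,t_i)$. Write $e_i=e_{q_i}$, and put
$$\alpha_0=\ell-e_1-e_2-e_3,\qquad \alpha_i=e_i-e_{i+1}\quad(i\ge1).$$

Let $W$ be generated by all permutations of the $e_p$ and the reflection $c\mapsto c+(c\cdot\alpha_0)\alpha_0$. It preserves $\omega$, and it contains $\mathrm{Bir}(\mathbb P^2)$ by the Noether–Castelnuovo theorem. Its *roots* are the elements of $W\alpha_0$.

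The reflections in $\alpha_0,\dots,\alpha_{n-1}$ generate the Coxeter group $W_n$ of type $E_n$, acting on $\mathbb R^{1,n}=\langle\ell,e_1,\dots,e_n\rangle$. After a permutation, any computation with finitely many classes and elements of $W$ takes place in some $W_n$. We may therefore use the standard properties of the chamber $\{c:c\cdot\alpha_i\ge0\text{ for all }i\}$; see [K, Chapter 3].

- An orbit meets the chamber at most once. Stabilisers in $W_n$ of chamber points are generated by simple reflections.
- For $c$ in the chamber and $w\in W_n$, the class $wc-c$ is a nonnegative combination of the $\alpha_i$. Hence $c'\cdot wc\ge c'\cdot c$ if $c'$ is also in the chamber.
- No root takes both strict signs on the chamber.

The classes
$$v_0=\ell,\quad v_1=\ell-e_1,\quad v_2=2\ell-e_1-e_2,\quad v_i=3\ell-e_1-\dots-e_i\ \ (3\le i\le9)$$
satisfy $v_i\cdot\alpha_j=\delta_{ij}$. Put $\widetilde V=Wv_0$, $\mathcal F=Wv_1$ and $\mathcal S=Wv_9$. These classes have nonnegative multiplicities, because $e_n$ lies in the chamber of $W_n$. Distinct elements of $\mathcal F\cup\mathcal S$ are nonproportional integral isotropic classes, so their product is at least $1$.

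The first chamber property gives *Noether reduction*. If $z\in\widetilde V\cup\mathcal F$ has degree greater than $1$, the quadratic reflection at its three largest multiplicities lowers its degree. In particular, $\widetilde V\cap\mathbb R^{1,n}=W_n\ell$.

For $F\in\mathcal F$ and $s\in\mathcal S$ put
$$J_F=\{x\in\widetilde V:x\cdot F=1\},\qquad H_s=\{x\in\widetilde V:x\cdot s=3\}.$$
If $\ell\in J_F$, then $F=\ell-e_p$ for some $p$. If $\ell\in H_s$, then $s$ is a permutation of $v_9$. Since $\omega=3$ on $\widetilde V$, the set $H_s$ then consists of the vertices supported on the nine points of $s$.

Consequently the nonempty graphs $P_S$ have as vertex sets the nonempty sets $P_s:=V\cap H_s$ with $s$ nef, the correspondence being $s=-K_S$.

Let $X$ be the graph on $\widetilde V$ obtained by making each $J_F$ a clique. Let $Y$ be obtained from $X$ by also making each $H_s$ a clique.

**Lemma 1.** The inclusion $\Gamma\to X$ is isometric. The subgraphs $V\cap H_s$ and $H_s$ are isometrically embedded in $X$. Moreover,
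$$\delta_s\le2d_X\ \text{ on }\widetilde V,\qquad d_X\le K\delta_s+K\ \text{ on }H_s,\tag{4}$$
and the horizontal coordinate is a quasi-isometry $H_s\to\mathbb R^8$.

*Proof.* Blow up $q_1,\dots,q_n$. The strict transform of the cuspidal cubic is an irreducible anticanonical curve. By adjunction, a smooth rational curve of square at most $-2$ would have square $-2$ and be disjoint from it. By the choice of the $t_i$, all coefficients of its class would vanish in $k$. This is impossible for a class of square $-2$.

So every birational morphism from this surface to $\mathbb P^2$ blows up distinct points, no three of them collinear. Every quadratic reflection is therefore realised, and $W_n\ell\subset V$.

Two vertices of $V$ are adjacent in $X$ exactly when they are adjacent in $\Gamma$, since Jonquières maps are those of comultiplicity one. Let $y\in V$. A permutation moves an $X$-geodesic from $\ell$ to $y$ into some $W_n\ell\subset V$, preserving the homaloidal type of its endpoint. So (BF) gives $d_\Gamma=d_X$ on $V$.

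Applying the second part of (BF) repeatedly, any two vertices of $V\cap H_s$ are joined by a geodesic inside $V\cap H_s$. Since $H_{v_9}=W_9\ell\subset V$, the same holds for $H_{v_9}$, and hence for every $H_s$.

We always have $x\cdot s\ge3$ and $F\cdot s\ge2$. So (2) gives $\delta_s(x,F)\le1$ for $x\in J_F$, which proves the first inequality in (4). Finally, $W_9$ is the affine Weyl group of type $E_8$. It acts properly and cocompactly on the horizontal space $\mathbb R^8$ of $\mathbb R^{1,9}$, and its generators move $\ell$ by at most one in $X$. The Švarc–Milnor lemma gives the rest. ∎

This proves Theorem A(1). For its last assertion, note that $v_9$ is nef, being the class of an irreducible curve of square zero.

## 3. Nearest vertices

Put
$$C=\{c\in\mathbb H:\ \omega(c)\ge0,\ \ c\cdot e\ge0\text{ for all }e\in We_1\}.$$
This set is convex and $W$-invariant, and it contains $\widetilde V$. It also contains the ray from any of its points towards any $z\in\mathcal F\cup\mathcal S$.

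Let $D$ be the set of points of $C$ that are supported on the $q_i$ and lie in the chamber. Each $W_n$ is discrete, so every $c\in C$ can be written $c=w\bar c$ with a unique $\bar c\in D$. The vertices of $\widetilde V$ nearest to $c$ are exactly the $w\ell$ with $c\in wD$. Choose one and call it $\pi c$.

For $0\le i\le8$ put $b_i(c)=\bar c\cdot\alpha_i$. If $b_i(c)>0$, then $v_i(c):=wv_i$ does not depend on the choice of $w$. Also put
$$\sigma(c)=\min_{s\in\mathcal S}c\cdot s=\bar c\cdot v_9.$$
The function $\log\sigma$ is $1$-Lipschitz. With $(n_0,\dots,n_8)=(3,2,4,6,5,4,3,2,1)$ we have $v_9=\sum n_i\alpha_i$. Hence
$$v_i\cdot v_9=n_i,\qquad\sigma=\sum_{i=0}^8n_ib_i,\qquad\sum n_i=30.\tag{5}$$

**Lemma 2.** Let $c\in C$ and $0\le i\le8$.

1. If $c'\in C$ and $\sqrt2\sinh\rho(c,c')<b_i(c)$, then $b_i(c')>0$ and $v_i(c')=v_i(c)$.
2. $\bar c\cdot v_1\le14+2/\sigma(c)$.
3. $\delta_{v_9}(\bar c,v_i)\le K_0$, for an absolute constant $K_0$.

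*Proof.* (1) The segment $[c,c']$ is a finite union of segments, each contained in some $wD$. On each of them, $\operatorname{arsinh}(b_i/\sqrt2)$ is the distance to a fixed hyperplane. This function is therefore $1$-Lipschitz, so it stays positive on $[c,c']$. Thus $v_i$ is defined throughout and is constant on each piece.

(2) Write
$$\bar c=a+m_9v_9-\sum_{j\ge10}m_je_j,\qquad a=\sum_{j\le8}b_jv_j.$$
The condition $\omega\ge0$ says that $\sum_{j\ge10}m_j\le\sigma$. Hence
$$1=a^2+2m_9\sigma-\sum_{j\ge10}m_j^2\ge a^2+m_9\sigma.$$
So $m_9\le1/\sigma$, and $b_j\le1$ for $j\ne1$. Now use $\bar c\cdot v_1=b_0+b_2+2(b_3+\dots+b_8)+2m_9$.

(3) Modulo $v_9$, the class $\bar c/\sigma$ is a convex combination of the $v_j/n_j$, plus a vector of Euclidean norm at most $1$. ∎

**Lemma 3.** Let $c,c'\in C$. The following hold for every choice of nearest vertices.

1. If $c\cdot F\le M$ with $F\in\mathcal F$, then $\sigma(c)\ge1/(2M)$ and $d_X(\pi c,J_F)\le4M^2$.
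2. If $c\cdot s\le1/2$ with $s\in\mathcal S$, then $c\cdot s'\ge1$ for every other $s'\in\mathcal S$. Hence $s=wv_9$ whenever $c\in wD$. Moreover $\pi c\in H_s$ and $\delta_s(c,\pi c)\le K_0$.
3. If $\rho(c,c')\le1$, then $d_X(\pi c,\pi c')\le K+K\rho(c,c')/\sigma(c)$ and $d_Y(\pi c,\pi c')\le K$.
4. If $\sigma(c),\sigma(c')\ge\tau>0$, then $d_X(\pi c,\pi c')\le K(\tau)\,e^{\rho(c,c')/2}$.

*Proof.* (1) The first claim follows from inequality (1). For the second, we may assume $c\in D$, $\pi c=\ell$, $F\in\mathbb R^{1,n}$ and $F\ne v_1$. The coefficient of $\alpha_1$ in $F-v_1$ is $F\cdot v_1\ge1$. Thus
$$M\ge c\cdot v_1+c\cdot\alpha_1=d-m_2\ge d/2.$$
Inequality (1) now gives $\ell\cdot F\le4M^2$, and Noether reduction finishes the proof.

(2) Use inequality (1) and Lemma 2(3).

(3) If $\sigma(c)\ge1/6$, Lemma 2(2) gives $F$ with $c\cdot F\le26$ and $c'\cdot F\le26e$, so part (1) applies. Otherwise part (2) applies to both points with the same $s$. Then $\delta_s(c,c')\le K\rho(c,c')/\sigma(c)$ by formula (3), and we use (4).

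(4) Cut $[c,c']$ into pieces of length at most $1$. At distance $t$ from the nearer endpoint we have $\sigma\ge\tau e^{-t}$. Sum the bounds from part (3). ∎

## 4. Nef classes

Let $N$ be the set of nef classes in $C$. It is convex and $\mathrm{Bir}(\mathbb P^2)$-invariant, and it contains $V$.

For $c\in N$, choose $\nu c\in V$ minimising $c\cdot x$ over $x\in V$. The minimum exists: a bound on $c\cdot x$ bounds the integer coordinates of $x$, and $c$ has finite support. The next lemma is a version of the Noether–Castelnuovo argument; compare [L1].

**Lemma 4.** Either $\nu c$ is nearest to $c$ in $\widetilde V$, or $\nu c\in J_F$ for some $F$ with $c\cdot F\le\sqrt2$. Consequently $d_X(\nu c,\pi c)\le K$, and the first alternative holds whenever $\sigma(c)\le1/4$.

*Proof.* Assume $\nu c=\ell$. Let $m_1\ge m_2\ge m_3$ be the largest multiplicities, at points $p_1,p_2,p_3$. By nefness, we can order the points so that each comes after those over which it lies.

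Suppose $m_1\le d/2$ and $m_1+m_2+m_3>d$. By nefness, the three points are not collinear, and $p_2,p_3$ are not both proximate to $p_1$. They are therefore the base points of a quadratic map that lowers $d$, a contradiction. So if $m_1\le d/2$, a permutation moves $c$ into $D$, and the first alternative holds.

Suppose $m_1>d/2$. Put $F=\ell-e_{p_1}$ and $\mu=c\cdot F/2$, so that $d>4\mu$. Blow up $p_1$, then perform elementary transformations at proper points of multiplicity $m>\mu$. Each replaces $m$ by $2\mu-m$, so the process stops. We reach a surface $\mathbb F_n$, with minimal section $\Sigma$, over which
$$c=-\mu K_{\mathbb F_n}+bF-\sum m_pe_p,\qquad0\le m_p\le\mu.$$
Let $m=\max m_p$, attained at a proper point $p$. We claim that $b\ge m$.

- If $n\ge3$, then $0\le c\cdot\Sigma=(2-n)\mu+b$.
- If $n=2$ and $p\in\Sigma$, then $0\le c\cdot(\Sigma-e_p)=b-m$.
- If $n=1$, then $\Sigma+F\in V$, so $3\mu+b\ge d>4\mu$.
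- In the remaining cases, the elementary transformation at $p$ leads to $\mathbb F_1$. Hence $\Sigma+(1+n/2)F-e_p\in V$, and $4\mu+b-m\ge d>4\mu$.

This proves the claim. Since $\omega(c)\ge0$, we have $\sum m_p\le8\mu+2b$. Using $m\le\min(b,\mu)$,
$$1=c^2\ge8\mu^2+4\mu b-m(8\mu+2b)\ge2\mu^2.$$
Thus $c\cdot F\le\sqrt2$. The consequences follow from Lemma 3. ∎

Put $\tau_0=10^{-4}$.

**Lemma 5.** If $c\in N$, $s\in\mathcal S$ and $c\cdot s\le\tau_0$, then $s$ is nef and $\nu c\in P_s$. Each $P_s$ is a clique of $\Delta$, and every edge of $\Delta$ lying in no $P_s$ has $\Gamma$-length at most $K$.

*Proof.* We first show that $s$ is nef if $\ell\in H_s$ and some $c\in N$ of degree $d$ has $c\cdot s\le\tau_0d$.

In this situation $-(c/d-s/3)^2\le\tau_0$, so the coordinates of $c/d$ and $s/3$ differ by at most $0.01$. The nine points of $s$ thus carry the nine largest multiplicities of $c$. By nefness they can be blown up successively, and $s=-K_S$ on the resulting surface $S$.

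The class $-K_S$ is effective. An irreducible curve $E$ with $s\cdot E<0$ is therefore exceptional, or is the strict transform of a curve of degree at most three. Its multiplicities have absolute value at most $2$. Then $c\cdot E/d\le-1/3+0.18<0$, a contradiction.

By Lemmas 4 and 3(2), this proves the first assertion. Applied to $c\in V$, it also shows that every map with at most nine base points and degree at least $3/\tau_0$ joins two vertices of some $P_s$. Maps of smaller degree have bounded length.

Finally, each configuration excluded by almost general position gives an effective class that is negative on $s$. So $P_s$ is a clique of $\Delta$. ∎

## 5. Geodesics, and the proof of Theorem A

We apply (KR) to a convex subset of $\mathbb H$ through the quasi-isometric graph in which points at distance at most $1$ are joined.

**Lemma 6.** Let $a,b\in C$.

1. For $c\in[a,b]$ we have $d_Y(\pi a,\pi c)+d_Y(\pi c,\pi b)\le d_Y(\pi a,\pi b)+K$.
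2. If $d_Y(\pi a,\pi b)\le R$, then $[a,b]$ is covered by at most $R+2$ horoballs $\{c\cdot z\le K(R)\}$ with $z\in\mathcal F\cup\mathcal S$.
3. On $V$ we have $d_Y\le d_\Delta$, and $d_Y\le R$ implies $d_\Delta\le K(R)$.

*Proof.* (1) In the graph on $C$, make each set $\{c\cdot z\le15\}$, $z\in\mathcal F\cup\mathcal S$, into a clique. By Lemma 2(2), $c$ and $\pi c$ lie in a common such set. So do any two adjacent vertices of $Y$.

By Lemma 3, $\pi$ is Lipschitz from this graph to $Y$; when $z\in\mathcal S$, first move a bounded distance towards $z$. Thus $\pi$ is a quasi-isometry. By (KR) and the Morse lemma, $\pi c$ is uniformly close to a geodesic from $\pi a$ to $\pi b$.

(2) Join $a$ to $b$ by the broken hyperbolic geodesic through the vertices of a $Y$-geodesic from $\pi a$ to $\pi b$. Each of its at most $R+2$ sides lies in one of the sets above. By thinness of triangles, $[a,b]$ lies within distance $R+2$ of their union.

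(3) The first inequality is clear. Let $a,b\in V$ with $d_Y(a,b)\le R$. Then $[a,b]\subset N$, and we cut it into segments using (2). The map $\nu:N\to\Delta$ is coarsely Lipschitz, by Lemmas 1 and 3–5.

A segment with $z\in\mathcal F$ has bounded image, by Lemmas 3(1), 4 and 1. A segment with $z\in\mathcal S$ lies in $\{c\cdot z\le\tau_0\}$ apart from at most two subsegments of length at most $K(R)$, because a geodesic spends bounded time between two fixed concentric horospheres. That smaller horoball is mapped by $\nu$ into a clique. ∎

The next lemma controls geodesics in the non-hyperbolic graph $X$.

**Lemma 7.** Let $x_0,\dots,x_n$ be an $(A,A)$-quasi-geodesic edge path in $X$. If $c\in[x_0,x_n]$ and $\sigma(c)\ge\tau$, then $\pi c$ is within $K(A,\tau)$ of the path.

*Proof.* Put $D_j=d_X(\pi c,x_j)$. The segment $I_j=[x_j,x_{j+1}]$ lies in some horoball $\{a\cdot F\le1\}$ with $x_j\in J_F$. Lemma 3(1) and (4) give
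$$D_j\le K(\tau)e^{\rho(c,I_j)/2}.$$
We may assume that $c$ lies on no $I_j$ and that $D_*=\min D_j\ge1$.

A convex set at distance $t$ from $c$ subtends an angle at most $Ke^{-t}$ at $c$. So $I_j$ subtends at most $K(\tau)/D_j^2$. These angles add up to at least a straight angle. For $r\ge1$, at most $K(A)r$ indices satisfy $D_j\le r$. Summing over dyadic ranges gives $1\le K(A,\tau)/D_*$. ∎

**Proof of Theorem A(2).** Let $E$ be the graph on $N$ in which each set $\{c\cdot F\le14+2/\tau_0\}$, $F\in\mathcal F$, is made a clique. It is hyperbolic by (KR). We show that it is quasi-isometric to $\Gamma^{\rm cusp}$.

Define $\iota:\Gamma^{\rm cusp}\to E$ to be the identity on $V$. It sends $(x,j)\in P_s\times\mathbb N$ to the point $c$ on the ray $[x,s)$ with $c\cdot s=3\cdot2^{-j}$. This point is nef. By formulas (3) and (4), $\iota$ is Lipschitz.

Define $\psi:E\to\Gamma^{\rm cusp}$ by $\psi c=\nu c$ if $\sigma(c)>\tau_0$. If $c\cdot s\le\tau_0$, use Lemma 5 to put
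$$\psi c=\big(\nu c,\ \lfloor\log_2(3/\sigma(c))\rfloor\big)\in P_s\times\mathbb N.$$

If $\rho(c,c')\le1$, Lemmas 1, 3(3) and 4 give $d_\Gamma(\nu c,\nu c')\le K+K/\sigma(c)$. Either $\psi c$ and $\psi c'$ have bounded levels, or they lie over the same $P_s$ at levels $\log_2(1/\sigma(c))+O(1)$. In both cases their distance is bounded. On each added clique, Lemma 3(1) bounds the levels and the diameter of the image of $\nu$. Thus $\psi$ is Lipschitz.

If $\sigma(c)>\tau_0$, then $c$ and $\iota\psi c$ lie in a common clique, by Lemmas 2(2) and 4. Otherwise their heights are comparable and their horizontal distance is at most $K_0$. So $\iota\psi$ is at bounded distance from the identity.

For $3\cdot2^{-j}\le\tau_0$ we have $\psi\iota(x,j)=(x',j)$ with $\delta_s(x,x')\le K_0$. All other vertices are boundedly close to $V$, which $\psi\iota$ fixes. So $\psi\iota$ is also at bounded distance from the identity. ∎

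**Proof of Theorem A(3).** If $s\ne s'$ and $y\in H_{s'}$, then (2) gives $\delta_s(y,s')^2\le2$. By (4), the $M$-neighbourhoods of $H_s$ and $H_{s'}$ therefore meet in a set of diameter at most $K(M)$.

Let $\phi:\mathbb R^r\to V$ be a quasi-isometric embedding, with $r\ge2$. Constants may now depend on those of $\phi$. Join distant points $a,b$ by the two halves of the boundary of a square with diagonal $ab$. Their images are quasi-geodesics that come close to each other only near their endpoints. By Lemma 7, if $c\in[\phi a,\phi b]$ and $\sigma(c)\ge\tau_0$, then $\pi c$ is boundedly close to $\phi a$ or to $\phi b$.

For $|a-b|$ large, Lemma 3(3) shows that the change between these alternatives occurs across a component of $\{\sigma<\tau_0\}$. This component lies in a single horoball. By Lemmas 4 and 5, both $\phi a$ and $\phi b$ are then boundedly close to some $P_{s(a,b)}$.

By the first paragraph, $s(a,b)$ is locally constant on $\{(a,b):|a-b|>R\}$ for large $R$. This set is connected because $r\ge2$. So the image of $\phi$ is close to a single $P_s$, which is unique. Theorem A(1) gives the statement about $r$. ∎

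## 6. The upper bound in Theorem B

Recall that $\operatorname{asdim}\le m$ means that, for each $R$, the space is covered by $m+1$ families of uniformly bounded sets, each family being $R$-disjoint.

Let $G$ be $X$ or $Y$. We prove that **the spheres about $\ell$ in $G$ have $\operatorname{asdim}\le7$ uniformly.** An annulus of bounded width lies in a bounded neighbourhood of a sphere, so (BD) then gives $\operatorname{asdim}G\le8$. Lemmas 1 and 6(3) transfer this bound to $\Gamma$ and $\Delta$.

As in Gromov's argument for hyperbolic groups (see [BeF]), we move points towards the base point and label them by where they stop. We arrange that they stop where $b_0$ is small. This leaves the eight coordinates $b_1,\dots,b_8$ to serve as colours.

### Step 1. Monotonicity

For $c\in C$, let $h(c)$ be the least value of $d_G(\ell,y)$ over the vertices $y$ nearest to $c$. Then $|h(c)-h(\pi c)|\le K$.

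*Claim: if $c\in[\ell,c']$, then $h(c)\le h(c')$.*

For a root $\alpha$, consider the folding map that reflects $\{z\cdot\alpha>0\}$ and fixes $\{z\cdot\alpha\le0\}$. It is $1$-Lipschitz on $G$. Indeed, a pair $(x,F)$ with $x\in J_F$, or $(x,s)$ with $x\in H_s$, lies in one translate of the chamber. So the folding acts on that pair as a single element of $W$.

Among the vertices $y$ that are nearest to some point of $[c,c']$ and satisfy $h(y)\le h(c')$, choose one of least degree. It is nearest to a point $a$ exactly when $a\cdot\alpha\ge0$ for all roots $\alpha$ with $y\cdot\alpha=1$. On our segment, these give finitely many distinct inequalities.

Let $a$ be the point of $[c,c']$ closest to $c$ at which they all hold. If $a\ne c$, one of these roots has $a\cdot\alpha=0$ and $\ell\cdot\alpha<0$. Then $y+\alpha$ is nearest to $a$ and has smaller degree, and folding gives $h(y+\alpha)\le h(y)$. This contradiction shows that $a=c$, proving the claim.

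### Step 2. Stopping points

Fix $R$. We will choose $T$ large, depending only on $R$. Let $Z=\{x\in\widetilde V:h(x)=n\}$. If $n\le T$, then $Z$ has diameter at most $2T$, so assume $n>T$. Put
$$U=\{c\in C:h(c)\le n-T\},\quad g=\sinh\rho(\cdot,U),\quad\theta=\min(\sigma,1/10),\quad\varphi=g/\theta.$$
For $x\in Z$, let $\gamma_x$ be the unit-speed hyperbolic geodesic from $\ell$ to $x$.

By Step 1, $U$ is a union of segments starting at $\ell$. For such a segment $I$, the function $\sinh\rho(c,I)$ is the supremum of $0$ and the functions $c\cdot\beta$, where $\beta^2=-1$ and $\beta\cdot I\le0$. Each $\gamma_x(t)\cdot\beta/\sinh t$ is nondecreasing, because $\ell\cdot\beta\le0$. Therefore
$$e^{-t}g(\gamma_x(t))\text{ is nondecreasing.}\tag{6}$$
Since $\log\theta$ is $1$-Lipschitz, $\varphi\circ\gamma_x$ is nondecreasing too.

We have $\varphi(\ell)=0$. Since $b_0(x)=1$, Lemma 2(1) gives $g(x)\ge1/\sqrt2$. So there is a first time $t_x$ at which $\varphi\circ\gamma_x=1/50$. Put $p_x=\gamma_x(t_x)$. Lemma 3(3) gives
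$$n-T<h(p_x)\le n-T+K.\tag{7}$$

As $p_x\notin U$, Lemma 2(1) also gives
$$b_0(p_x)\le\sqrt2\,g(p_x)<\sigma(p_x)/30.$$
By (5), we can choose $i(x)\in\{1,\dots,8\}$ with $b_{i(x)}(p_x)\ge\sigma(p_x)/30$.

Put $K_1=K_0+3$. For $s\in\mathcal S$ define the *flat piece*
$$Z_s=\{x\in Z:\ p_x\cdot s\le1/4,\ \ \delta_s(\ell,p_x)\ge K_1\}.$$
Call $x$ *ordinary* if it lies in no flat piece. The *ordinary pieces* are
$$Z_{i,v}=\{x\text{ ordinary}:\ i(x)=i,\ v_i(p_x)=v\}.$$
The pieces of the two kinds partition $Z$.

### Step 3. The size of the pieces

For $c\in[\ell,x]$, Lemmas 6(1) and 7 give
$$d_G(x,\pi c)\le n-h(c)+K,\tag{8}$$
provided that $G=Y$ or $\sigma(c)\ge1/4$.

*Ordinary pieces have diameter at most $2T+K$.*

If (8) applies to $p_x$, it gives $d_G(x,\pi p_x)\le T+K$. Otherwise $p_x\cdot s<1/4$ for some $s$. Take $c\in[\ell,p_x]$ with $c\cdot s=1/4$. Then $\delta_s(c,p_x)<K_1$, so $d_X(\pi c,\pi p_x)\le K$. Applying (8) to $c$ gives the same bound.

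Now let $x,x'\in Z_{i,v}$. If $i=1$, both $\pi p_x$ and $\pi p_{x'}$ lie in the clique $J_v$. If $i\ge2$, then $v^2\ge1$ and both vertices have product at most $3$ with $v$. Their hyperbolic distance is then bounded, and so is their distance in $G$.

*For fixed $T$, the flat pieces have $\operatorname{asdim}\le7$ uniformly.*

For $G=Y$ they are uniformly bounded, by (8). Let $G=X$ and $x\in Z_s$. Apply (8) and Step 1 to the last point $c\in[p_x,x]$ with $c\cdot s=1/4$. This gives $d_X(x,H_s)\le T+K$.

Let $z\in H_s$ be a vertex nearest to the point of height $2$ vertically above $\ell$. The projection of $\ell$ onto the horoball $\{c\cdot s\le3\}$ is within hyperbolic distance $K$ of $z$. So for $y\in H_s$, the segment $[\ell,y]$ passes within $K$ of $z$. Lemmas 3 and 7 give
$$|h(y)-h(z)-d_X(z,y)|\le K.$$
Thus, for some $M=M(T)$, the piece $Z_s$ lies in the $M$-neighbourhood of
$$A=\{y\in H_s:\ |d_X(z,y)-(n-h(z))|\le M\}.$$

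View $H_s$ in $\mathbb R^8$ by Lemma 1. For each $a$ there is $a'$, independent of $n$ and $s$, such that every ball of radius $a'$ contains a point at distance at least $a$ from $A$. Indeed, if $n-h(z)$ is large, one moves away from $A$ along a geodesic of $H_s$ towards $z$. Otherwise $A$ has bounded diameter.

Tile $\mathbb R^8$ by cubes of side $4a'$, and choose such a point within $a'$ of the centre of each cube. Project radially from it to the boundary of the cube, then rescale by $1/(4a')$. This maps $A$ to the 7-skeleton of the unit grid. Sets of bounded diameter have uniformly bounded preimages, and distances less than $a/2$ are multiplied by at most $K/a$.

The 7-skeleton has a fixed periodic cover by eight uniformly bounded families, each with positive separation. Pulling it back, with $a$ arbitrarily large, proves the assertion.

### Step 4. Neighbouring geodesics

*Claim: given $\epsilon>0$, the following holds for $T$ large in terms of $R$ and $\epsilon$. If $x,x'\in Z$ and $d_G(x,x')\le R$, then both geodesics are defined on $[0,t_x+1]$, and on this interval*
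$$\rho(\gamma_x(t),\gamma_{x'}(t))\le\begin{cases}\epsilon&\text{always},\\ \epsilon\,\theta(p_x)^2&\text{if }x\text{ is ordinary.}\end{cases}\tag{9}$$

Let $t^*$ be the last time at which both geodesics are defined and are at distance at most $1$. Put $q=\gamma_x(t^*)$. The quantity $\sinh(\rho(\gamma_x(t),\gamma_{x'}(t))/2)$ is proportional to $\sinh t$. So for $t\le t^*$ the distance is at most $2e^{t-t^*}$. By thinness of triangles, $q$ is within $K$ of $[x,x']$.

It follows that $d_G(x,\pi q)\le K(R)$. For $Y$ this is Lemma 6(1), together with Lemma 3(3). For $X$, the argument of Lemma 6(2) gives $q\cdot F\le K(R)$, with $J_F$ meeting a geodesic from $x$ to $x'$. Lemma 3(1) then applies, and also gives $\sigma(q)\ge\kappa$ for some $\kappa=\kappa(R)\in(0,1/2]$.

For large $T$, Step 1 and (7) now give
$$t^*>t_x,\qquad d_G(\pi p_x,\pi q)\ge T-K(R).$$
By Lemma 3(3), $t^*-t_x\to\infty$ uniformly as $T\to\infty$. This proves the first case of (9). It also proves the second case whenever $\sigma(p_x)$ exceeds any prescribed positive threshold.

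Suppose then that $x$ is ordinary and that $p_x\cdot s=1/u$ with $u\ge\max(10,2/\kappa)$. We have $q\cdot s\ge\kappa$. For $Y$, this holds because $\pi q$ and $\pi p_x$ cannot both lie in $H_s$. Since $p_x\in[\ell,q]$ and $\delta_s(\ell,p_x)<K_1$, the formulas (3) give
$$\delta_s(p_x,q)\ge\frac{u^2}{2K_1},\qquad e^{t^*-t_x}\ge\frac{\kappa u^3}{8K_1^2}.$$
So the distance in (9) is at most $K(R)u^{-3}$. This is at most $\epsilon u^{-2}$ once $u$ exceeds a threshold depending only on $R$ and $\epsilon$. The claim follows.

### Step 5. Separation

We take $\epsilon$ to be a sufficiently small absolute constant. Let $x,x'\in Z$ with $d_G(x,x')\le R$.

**(a) If $x\in Z_{i,v}$, then $b_i(p_{x'})>0$ and $v_i(p_{x'})=v$.**

Put $\theta_0=\theta(p_x)$ and $\eta=\theta_0/200$; note that $t_x\ge\rho(p_x,U)>\eta$. We first show that on $[t_x-\eta,t_x+\eta]$, the function $\log\theta\circ\gamma_x$ grows at rate at most $1-\kappa_0$, for an absolute $\kappa_0>0$.

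If $\sigma(p_x)>1/4$, this function is constant there. Otherwise, use the half-space model for the $s$ with $p_x\cdot s\le1/4$. On our interval the height $u$ is at least $1$, and the horizontal distance from $\ell$ is at most $K_1+1$.

The function $\theta$ can increase only while the geodesic descends. Since $\ell$ has height at most $1/3$, the geodesic has then already passed the top of its semicircle. Its radius $r$ therefore satisfies $r^2\le(K_1+1)^2+1/9$. The rate of growth is at most $\sqrt{1-u^2/r^2}\le1-\kappa_0$, as required.

By (6), we obtain
$$\varphi(\gamma_x(t_x-\eta))\le e^{-\kappa_0\eta}/50,\qquad\varphi(\gamma_x(t_x+\eta))\ge e^{\kappa_0\eta}/50.$$
On the unit ball about $p_x$, the function $\varphi$ is $K/\theta_0$-Lipschitz. By (9), replacing $\gamma_x$ by $\gamma_{x'}$ changes these two values by at most $K\epsilon\theta_0$. For small $\epsilon$, they remain on opposite sides of $1/50$.

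Hence $|t_{x'}-t_x|\le\eta$ and $\rho(p_x,p_{x'})\le\theta_0/100$. Since $b_i(p_x)\ge\theta_0/30$, Lemma 2(1) proves (a). In particular, for fixed $i$ the sets $Z_{i,v}$ are $R$-disjoint.

**(b) The flat pieces are $R$-disjoint.**

Suppose $x\in Z_s$ and $x'\in Z_{s'}$, with $t_{x'}\le t_x$. Let $t_1<t_x$ satisfy $\gamma_x(t_1)\cdot s=1/2$. Then $t_x-t_1\ge\log2$, so (6) gives $\varphi(\gamma_x(t_1))\le1/100$.

By (9), $\varphi(\gamma_{x'}(t_1))<1/50$. So $t_1<t_{x'}\le t_x$, and (9) gives $p_{x'}\cdot s<1$. Lemma 3(2) forces $s=s'$.

**(c) An ordinary piece is within distance $R$ of at most one flat piece.**

Suppose $Z_{i,v}$ is within $R$ of $Z_s$. By (a) and Lemmas 2(3) and 3(2),
$$v\cdot s=n_i,\qquad\delta_s(\ell,v)\ge K_1-K_0=3.$$
Suppose the same holds for some $s'\ne s$. By symmetry, assume $\ell\cdot s'\le\ell\cdot s$. Since $s\cdot s'\ge1$, formula (2) gives $\delta_s(\ell,s')^2\le2$ and $\delta_s(v,s')^2\le2$. So $\delta_s(\ell,v)\le2\sqrt2<3$, a contradiction.

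### Step 6. Colouring

We finish with the usual saturation argument [BD]. Fix $T$ as in Step 4, and let $B$ bound the diameters of the ordinary pieces. Give $Z_{i,v}$ the colour $i$.

By Step 3, each flat piece can be partitioned into uniformly bounded *tiles*, coloured $1,\dots,8$, so that its distinct tiles of the same colour are more than $B+2R$ apart.

Consider a chain of points of one colour, with steps of length at most $R$. By (a), it cannot pass directly between two ordinary pieces. By (b) and (c), two successive tiles visited by the chain belong to the same flat piece. They are within $B+2R$ of each other, so they coincide.

The chain therefore meets at most one tile, and it has uniformly bounded diameter. So the $R$-connected components of the eight colour classes form the required cover of $Z$, with bounds independent of $n$. ∎

## 7. The lower bound in Theorem B

For $\Gamma$, the lower bound follows from Theorem A(1). For $\Delta$, by Lemma 6(3), it suffices to treat $(V,d_Y)$.

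The set $\mathbb H\cap\mathbb R^{1,10}\cap\ker\omega$ is a $W_{10}$-invariant copy of $\mathbb H^9$. A point of it in the chamber of $W_{10}$ has $m_{10}=c\cdot v_9>0$. It therefore lies in the chamber of every $W_n$, and hence in $D$. So $\mathbb H^9\subset C$, and we may choose $\pi$ with $\pi(\mathbb H^9)\subset W_{10}\ell\subset V$.

Choose a hyperplane $\Pi\cong\mathbb H^8$ in $\mathbb H^9$ whose boundary avoids the countably many rational isotropic lines.

*Claim: if segments $[a_j,a_j']\subset\Pi$ meet a fixed compact set and their lengths tend to infinity, then $d_Y(\pi a_j,\pi a_j')\to\infty$.*

Suppose not, and pass to a subsequence. Lemma 6(2) gives subsegments that start in a fixed compact set, have lengths tending to infinity, and lie in horoballs $\{c\cdot z_j\le M\}$. By (1), the $z_j$ have bounded degree. So we may assume that their orthogonal projections to $\mathbb R^{1,10}$ all equal one positive integral class $z$.

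In the limit we get a ray in $\Pi$ on which $c\cdot z\le M$. Then $z$ is isotropic and represents the endpoint of this ray. This contradicts the choice of $\Pi$ and proves the claim.

In polar coordinates on $\Pi$, consider the topological 8-cube $Q=I\times[r_1,r_2]$, where $I\subset S^7$ is a fixed embedded 7-cube. Segments joining opposite lateral faces meet a fixed ball, and they are long when $r_1$ is large. Choose first $r_1$ and then $r_2$ large. By the claim, the images under $\pi$ of any two opposite faces of $Q$ are then as far apart as we wish.

Suppose $\operatorname{asdim}(V,d_Y)\le7$. Take a uniformly bounded cover of $V$ such that each ball of radius $K$ meets at most eight members, with $K$ as in Lemma 3(3). The open $1$-neighbourhoods of the preimages of these members cover $Q$ with multiplicity at most eight. For suitable $r_1,r_2$, none of them meets two opposite faces. This contradicts Lebesgue's covering theorem, and Theorem B is proved. ∎

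## 8. Proof of Corollary C

Suppose $\lambda(f)>1$. Then $f$ translates an axis in the completion of $\mathbb H$ by $l=\log\lambda(f)$. By the gap theorem of [BC], $\lambda(f)$ is at least Lehmer's number, so $l>0.16$.

Let $z\in\mathcal F\cup\mathcal S$. We have $fz\ne z$, since no horoball contains a whole geodesic. Suppose a segment of the axis of length $l+L$ lies in $\{c\cdot z\le M\}$. Then a segment of length $L$ satisfies $c\cdot(z+fz)\le2M$. As $(z+fz)^2\ge2$, this inequality defines a ball of radius at most $K(M)$. Hence each such horoball contains a length at most $K(M)l$ of the axis.

Fix a point $a$ on the axis. The segments $[f^{-n}\ell,f^n\ell]\subset C$ converge to the axis uniformly on compact subsets of it. So for any $m$ and $J$, there are points $c_0,\dots,c_J\in C$, in this order on a geodesic, with $\rho(c_j,f^{jm}a)\le1$.

Let $K_2$ be the constant of Lemma 6(1). By Lemma 6(2) and the preceding bound, some absolute constant $m$ ensures that
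$$d_Y(\pi c_j,\pi c_{j+1})\ge K_2+1\quad\text{for all }j.$$
Lemma 6(1) then gives $d_Y(\pi c_0,\pi c_J)\ge J$. The distances $\rho(c_0,\ell)$ and $\rho(c_J,f^{Jm}\ell)$ are bounded independently of $J$. So $f$ has stable translation length at least $1/m$ on $Y$, and therefore on $\Delta$ and on $\Gamma$.

Now suppose $\lambda(f)=1$. By the classification of Gizatullin, Diller–Favre and Cantat (see [C]), there are three cases.

- The degrees of the iterates are bounded. Then orbits in $\Gamma$ are bounded.
- A conjugate of $f$ preserves a pencil of lines. Then $f$ preserves a clique of $\Gamma$.
- $f$ is a Halphen twist. It is conjugate to an automorphism of a Halphen surface $S$ that acts with infinite order on $\operatorname{Pic}S$.

In the last case $f$ preserves the clique $P_S$ of $\Delta$. It acts on the horizontal $\mathbb R^8$ as an element of infinite order of a fixed crystallographic group, namely the stabiliser of $v_9$ in $O(\mathbb Z^{1,9})$. Such elements have translation lengths bounded away from zero, so (4) bounds $\mathfrak d(f)$ from below. ∎

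Lonjou [L2] asked whether the action on $\Delta$ is acylindrical. It is not. For a loxodromic monomial map $f$, the infinite diagonal torus fixes every vertex $f^n\ell$, and these vertices form an unbounded set by Corollary C.

## References

- [BD] G. Bell, A. Dranishnikov, *A Hurewicz-type theorem for asymptotic dimension and applications to geometric group theory*, Trans. Amer. Math. Soc. 358 (2006).
- [BeF] G. Bell, K. Fujiwara, *The asymptotic dimension of a curve graph is finite*, J. London Math. Soc. 77 (2008).
- [BC] J. Blanc, S. Cantat, *Dynamical degrees of birational transformations of projective surfaces*, J. Amer. Math. Soc. 29 (2016).
- [BF] J. Blanc, J.-P. Furter, *Length in the Cremona group*, Ann. H. Lebesgue 2 (2019); arXiv:1803.05896.
- [C] S. Cantat, *The Cremona group*, Proc. Sympos. Pure Math. 97.1 (2018).
- [GM] D. Groves, J. Manning, *Dehn filling in relatively hyperbolic groups*, Israel J. Math. 168 (2008).
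- [H] B. Harbourne, *Blowings-up of $\mathbb P^2$ and their blowings-down*, Duke Math. J. 52 (1985).
- [K] V. Kac, *Infinite dimensional Lie algebras*, 3rd ed., Cambridge University Press, 1990.
- [KR] I. Kapovich, K. Rafi, *On hyperbolicity of free splitting and free factor complexes*, Groups Geom. Dyn. 8 (2014).
- [L1] A. Lonjou, *Pavage de Voronoï associé au groupe de Cremona*, Publ. Mat. 63 (2019).
- [L2] A. Lonjou, *Sur l'hyperbolicité de graphes associés au groupe de Cremona*, Épijournal Géom. Algébrique 3 (2019), Article 11.
- [W] D. Wright, *Two-dimensional Cremona groups acting on simplicial complexes*, Trans. Amer. Math. Soc. 331 (1992).
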